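\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Om}{\Omega}
\newcommand{\dO}{\partial\Omega}

\begin{document}

\title{Minkowski addition, convexity and isoperimetric inequalities for Hessian equations of any order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We show that Salani's comparison theorem for Minkowski combinations of solutions of $S_k(D^2u)=1$ fails for every $3\le k\le n$, so that its exact range is $k\le2$. For every $3\le k\le n-1$, both the torsion function and the eigenfunction of $S_k$ can have a nonconvex sublevel set in a uniformly convex domain of $\R^n$. Nevertheless, the Faber--Krahn and Saint-Venant inequalities, previously derived from convexity, are true for all $k$. We prove them, with equality cases, for starshaped $(k-1)$-convex domains.
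\end{abstract}

\section{Introduction}

For the Laplacian, three kinds of results usually come together: convexity of solutions in convex domains, comparison of solutions under Minkowski addition, and isoperimetric inequalities for the related functionals; see \cite{BL,Bo,Co}. This paper studies to what extent they persist for the Hessian operator $S_k(D^2u)$, the $k$-th elementary symmetric function of the eigenvalues of $D^2u$. We consider the problem
\begin{equation}\label{P}
\left\{\begin{array}{ll}
S_k(D^2u)=\lambda(-u)^p\quad&\text{in }\Om\subset\R^n,\\
u<0&\text{in }\Om,\\
u=0&\text{on }\dO,
\end{array}\right.
\end{equation}
with $0\le p\le k$ and $\lambda>0$. For $p=0$ and $\lambda=1$ the solution is the \emph{torsion function}, and $\tau_k(\Om)=(\int_\Om|u|\,dx)^k$ is the \emph{$k$-torsional rigidity}. For $p=k$ the constant $\lambda$ is the \emph{eigenvalue} $\Lambda_k(\Om)$.

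Let $u_0,u_1,u_t$ be the torsion functions of two smooth uniformly convex domains $\Om_0,\Om_1$ and of $\Om_t=(1-t)\Om_0+t\Om_1$. The main theorem of Salani \cite[Theorem 5.1]{Sa} states that, for $k=2$ and $n=3$,
\begin{equation}\label{comp}
\sqrt{-u_t((1-t)z_0+tz_1)}\ge(1-t)\sqrt{-u_0(z_0)}+t\sqrt{-u_1(z_1)},\qquad z_i\in\Om_i .
\end{equation}
This contains the convexity of $-\sqrt{-u}$, due to Ma and Xu \cite{MX}, and it implies the Brunn--Minkowski inequality for $\tau_2$. For the eigenfunction, $-\log(-u)$ is convex by Liu, Ma and Xu \cite{LMX}. In \cite[Section 8.3]{Sa} both convexity properties are conjectured for $k>2$.

Li, Ma, Qiu and Salani \cite{LMQS} recently extended the convexity theorems and the Brunn--Minkowski inequalities to $k=2$ and all $n$. They also extended the matrix lemma behind \eqref{comp}, so the proof of \eqref{comp} in \cite{Sa} now works for $k=2$ in every dimension. For $k=1$ the inequality is classical \cite{Bo,Co}. In the opposite direction, \cite{LMQS} gives one counterexample: a torsion function with a nonconvex sublevel set, for $(k,n)=(3,4)$.

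Our first two results settle all the remaining cases.

\begin{thm}\label{T1}
Let $3\le k\le n$, $0\le p<k$ and $\lambda=1$. There exist smooth uniformly convex domains $\Om_0,\Om_1\subset\R^n$ and points $z_i\in\Om_i$ such that the solutions of \eqref{P} in $\Om_0$, $\Om_1$ and $\Om_{1/2}$ satisfy
$$
u_{1/2}\Big(\frac{z_0+z_1}2\Big)>\max\{u_0(z_0),u_1(z_1)\}.
$$
\end{thm}

Thus \eqref{comp} holds for all pairs of domains if and only if $k\le 2$. For $k\ge3$ it cannot be repaired by replacing the square root with another increasing function, not even for the Monge--Amp\`ere equation.

\begin{thm}\label{T2}
Let $3\le k\le n-1$ and $0\le p\le k$. There exists a smooth uniformly convex domain $\Om\subset\R^n$ in which the solution of \eqref{P} has a nonconvex sublevel set.
\end{thm}

Hence the torsion function and the eigenfunction have convex sublevel sets in all such domains exactly when $k\in\{1,2,n\}$. To our knowledge, no counterexample for the eigenfunction was known for any $(k,n)$.

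In \cite{Sa}, convexity is also the way to isoperimetric inequalities. For $k\ge2$, let $\Om^*$ be the ball with the same value of $\int_{\dO}S_{k-2}(\kappa)$ as $\Om$, where $\kappa$ is the vector of principal curvatures. In other words, $\Om^*$ has the same quermassintegral $W_{k-1}$. The symmetrization of Tso \cite{Tso} and Trudinger \cite{Tr} compares $\Om$ with $\Om^*$ when the solution has convex sublevel sets. For general sublevel sets it needs Alexandrov--Fenchel inequalities for $(k-1)$-convex sets, of which no complete proof is available; see \cite[Section 8.2]{Sa}. The problem has therefore remained open for $3\le k\le n-1$, even among convex domains \cite{DG,MPS}. Theorem \ref{T2} shows that the missing convexity is false, but we can do without it.

\begin{thm}\label{T3}
Let $2\le k\le n$ and let $\Om\subset\R^n$ be a smooth, strictly starshaped, strictly $(k-1)$-convex domain. Then
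$$
\Lambda_k(\Om)\ge\Lambda_k(\Om^*)\qquad\text{and}\qquad\tau_k(\Om)\le\tau_k(\Om^*).
$$
Equality holds in either inequality if and only if $\Om$ is a ball.
\end{thm}

This extends \cite[Theorem 8.2]{Sa} to all $k$ and $n$, and to the starshaped domains suggested in \cite[Remark 8.1]{Sa}. The constraint is the right one: for $j<k-1$, the ball does not maximize $\tau_k$ among convex sets with given $W_j$ \cite{MPS}.

\medskip
The counterexamples come from corrugating a small cap of a ball in $\R^k$. Near the cap, \eqref{P} reduces to the model equation $\det D^2U=s^p$ in a half-space (compare \cite{Sav2}). The second order response to the corrugation is driven by $S_2$ of its tangential Hessian. This term changes sign as soon as there are two tangential directions, that is, when $k\ge3$. Passing from a local model to an exact solution by barriers is also the strategy of Qiu \cite{Qiu} for the special Lagrangian equation. For the eigenfunction there is no comparison principle, and the passage needs the additional argument of Proposition \ref{close}.

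Theorem \ref{T3} is proved by showing that both functionals are monotone along the inverse curvature flow used by Guan and Li \cite{GL}. Shape derivatives were combined with a curvature flow in \cite{BNT} for the Monge--Amp\`ere operator and in \cite{HLXY} for the Laplacian. The Heintze--Karcher inequality was combined with an inverse flow in \cite{BHW}. Here we apply that inequality to the level sets of the solution, which are always mean convex.

The paper is organized as follows. Section 2 collects notation and known results. Section 3 analyzes the corrugated ball. Theorems \ref{T1} and \ref{T2} are proved in Section 4, and Theorem \ref{T3} in Section 5. Section 6 contains remarks and open problems, among them the Brunn--Minkowski inequality for $3\le k\le n-1$, which we do not decide.

\section{Preliminaries}

\subsection{Notation}
Domains are bounded and connected, and smooth means $C^\infty$. We set $S_0=1$, and $S_j=0$ if $j$ exceeds the number of variables. We write $\Gamma_k=\{S_1>0,\dots,S_k>0\}$, both for vectors and for symmetric matrices. A smooth domain with outer normal $\nu$ is \emph{strictly $(k-1)$-convex} if $\kappa\in\Gamma_{k-1}$ on $\dO$. It is \emph{strictly starshaped} if $x\cdot\nu>0$ on $\dO$ for some choice of the origin. Repeated indices are summed.

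\subsection{Hessian operators and Hessian equations}
For the facts in this subsection see \cite{CNS,W2}. Let $S_j^{il}(A)=\partial S_j/\partial A_{il}$. Then
\begin{equation}\label{alg}
S_j^{il}A_{il}=jS_j,\qquad S_{j+1}^{ii}=(n-j)S_j,\qquad S_j^{il}A_{lm}=S_j\delta_{im}-S_{j+1}^{im},
\end{equation}
and the rows of $S_j^{il}(D^2u)$ are divergence free. If $A\in\Gamma_k$, then $(S_k^{il}(A))$ is positive definite. If moreover $A'\ge A$, then $A'\in\Gamma_k$ and $S_k(A')\ge S_k(A)$. G\aa rding's inequality reads
\begin{equation}\label{gar}
S_k^{il}(A)A'_{il}\ge k\,S_k(A)^{1-1/k}S_k(A')^{1/k},\qquad A,A'\in\Gamma_k .
\end{equation}

Solutions are always \emph{admissible}, meaning that $D^2u\in\Gamma_k$ in $\Om$. Their regular level sets then have $\kappa\in\Gamma_{k-1}$. In a smooth strictly $(k-1)$-convex domain, \eqref{P} has a solution $u\in C^\infty(\Om)\cap C(\overline\Om)$ for every $p<k$ and $\lambda>0$ \cite{CNS,W,CW}, and $u\in C^\infty(\overline\Om)$ if $p=0$. For $p=k$ there is a unique $\lambda=\Lambda_k(\Om)$ with a solution $u\in C^\infty(\Om)\cap C^{1,1}(\overline\Om)$, and $u$ is unique up to a positive factor \cite{W}. A positive multiple of a solution is again a solution, with a different $\lambda$ if $p<k$.

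Let $u,u'$ be solutions in $\Om,\Om'$ with constants $\lambda,\lambda'$, and let $\overline\Om\subset\Om'$. At a point where $m=\max u/u'$ is attained we have $D^2u\ge mD^2u'$, and so
\begin{equation}\label{touch}
\lambda m^p\ge\lambda'm^k .
\end{equation}
Hence $\Lambda_k(\Om)\ge\Lambda_k(\Om')$, and $u\ge u'$ if $p<k$ and $\lambda=\lambda'$. For $p<k$, comparing with dilations shows that the solution in a strictly starshaped domain is unique.

The following inequality of Picone type is used in both parts of the paper.

\begin{lem}\label{picone}
Let $\Phi,u<0$ be smooth admissible functions in $\Om$ with $S_k(D^2\Phi)=\lambda_0(-\Phi)^p$ and $S_k(D^2u)=\lambda(-u)^p$. Assume that $p=k$, or that $p<k$ and $\Phi\le u$. Let $a^{ij}=S_k^{ij}(D^2\Phi)$. Then, for every Lipschitz $\chi$ with compact support in $\Om$,
$$
k\lambda_0\big((\lambda/\lambda_0)^{1/k}-1\big)\int|\Phi|^{p+1}\chi^2\le\int\Phi^2a^{ij}\chi_i\chi_j .
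$$
\end{lem}

\begin{proof}
Let $f=u/\Phi$. In both cases $f^{p/k}\ge f$, so \eqref{gar} gives
\begin{equation}\label{lin}
a^{ij}u_{ij}\ge k\lambda_0(\lambda/\lambda_0)^{1/k}|\Phi|^pf^{p/k}\ge k\lambda_0(\lambda/\lambda_0)^{1/k}|\Phi|^pf .
\end{equation}
Since $a^{ij}\Phi_{ij}=k\lambda_0|\Phi|^p$, we obtain
$$
-(\Phi^2a^{ij}f_i)_j=u\,a^{ij}\Phi_{ij}-\Phi\,a^{ij}u_{ij}\ge k\lambda_0\big((\lambda/\lambda_0)^{1/k}-1\big)|\Phi|^{p+1}f .
$$
Multiply by $\chi^2/f$, integrate by parts, and use $a^{ij}f_i(\chi^2/f)_j\le a^{ij}\chi_i\chi_j$.
\end{proof}

We also need Savin's theorem on small perturbations \cite[Theorem 1.1]{Sav}, in the following form. \emph{Let $\Psi<0$ be a smooth admissible solution of $S_k(D^2u)=\lambda(-u)^p$ near a closed ball. For every $\varepsilon>0$ there is $\varepsilon'>0$ such that every admissible solution $u$ with $|u-\Psi|\le\varepsilon'$ in the ball satisfies $|D^2u-D^2\Psi|\le\varepsilon$ in the ball of half the radius. The number $\varepsilon'$ is uniform for $(\Psi,\lambda)$ in a compact family.} To apply \cite{Sav} to $u-\Psi$, write the equation as
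$$
\sup\{s:\ D^2u-sI\in\Gamma_k,\ S_k(D^2u-sI)\ge\lambda(-u)^p\}=0 .
$$
This operator is elliptic on all matrices, and it is smooth and uniformly elliptic near $(D^2\Psi,\Psi)$.

\subsection{Two results from geometry}
The \emph{Heintze--Karcher inequality} \cite{Ros} states that a smooth domain $G\subset\R^n$ with $S_1(\kappa)>0$ satisfies
\begin{equation}\label{HK}
\int_{\partial G}\frac{n-1}{S_1(\kappa)}\ge n|G|,
\end{equation}
with equality only for balls.

Let $2\le k\le n$ and $c_*=\frac{k-1}{n-k+1}$, and let $\Om$ be as in Theorem \ref{T3}. By Gerhardt \cite{Ge} and Urbas \cite{Ur}, the flow of $\dO$ with outer normal speed $S_{k-2}(\kappa)/S_{k-1}(\kappa)$ is smooth for all $t\ge0$. It preserves strict starshapedness and strict $(k-1)$-convexity. After dilation by $e^{-c_*t}$ it converges smoothly to a sphere. The dilated domains, which in Section 5 we call $\Om_t$, move with normal speed
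\begin{equation}\label{speed}
\phi=\frac{S_{k-2}(\kappa)}{S_{k-1}(\kappa)}-c_*\,x\cdot\nu .
\end{equation}
Along the undilated flow $\frac d{dt}\int S_{k-2}(\kappa)=(k-1)\int S_{k-2}(\kappa)$, see \cite{GL}. This integral is homogeneous of degree $n-k+1$, so it is constant along $\Om_t$. Therefore $\Om_t\to\Om^*$.

\section{The corrugated ball}

In this section and the next, $3\le k\le n$ and $0\le p\le k$. We write
$$
z=(y,x)\in\R^k\times\R^{n-k},\qquad y=(y',y_k),\qquad r=|y|,
$$
and $B_R=\{y:\ r<R\}$, $B=B_1$. Constants $c,C$ never depend on the small parameter $\delta$, and $o(1)$ refers to $\delta\to0$.

\subsection{The domains}
Let $\Phi=\Phi(r)$ be the radial solution of $\det D^2\Phi=\lambda_0(-\Phi)^p$ in $B$ vanishing on $\partial B$, with $\lambda_0$ chosen so that $\Phi'(1)=1$. We have
$$
(\Phi')^k=k\lambda_0\int_0^r|\Phi(\rho)|^p\rho^{k-1}d\rho,\qquad\Phi''=\lambda_0|\Phi|^p(r/\Phi')^{k-1}.
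$$
Hence $\Phi\in C^2(\overline B)$, $c\le\Phi'/r\le C$ and $c(1-r)\le|\Phi|\le1-r$. As a function of $z$, $\Phi$ is an admissible solution of $S_k(D^2\Phi)=\lambda_0(-\Phi)^p$ in $B\times\R^{n-k}$.

Let
$$
\omega(\xi)=3+\cos\xi_1+\cos\xi_2,\qquad\xi\in\R^{k-1},
$$
so that $1\le\omega\le5$. Let $\Theta$ be the set of unit vectors $\theta\in\R^k$ with $\theta_k<0$ and $|\theta'|\le\delta^{1/4}$. For $t\ge0$ define
$$
K_t=\{y\in B:\ y\cdot\theta<1-\delta t\,\omega(\theta'/\sqrt\delta)\ \text{ for all }\theta\in\Theta\}.
$$
The set $\{(y,t):y\in K_t\}$ is convex, and $K_t$ decreases with $t$. Moreover
\begin{equation}\label{incl}
B_{1-5\delta t}\subset K_t,\qquad B\setminus K_t\subset\{1+y_k\le11\sqrt\delta\}\quad\text{if }t\le\delta^{-1/2}.
\end{equation}
For the second inclusion, let $y\in B$ and $1-y\cdot\theta\le5\sqrt\delta$ with $\theta\in\Theta$. Then $|y-\theta|^2\le10\sqrt\delta$ and $|\theta+e_k|^2=2(1+\theta_k)\le2\sqrt\delta$, and it suffices to write
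$$
1+y_k=(1-y\cdot\theta)+(y-\theta)\cdot(\theta+e_k)+(1+\theta_k).
$$

Near the point $-e_k$, set $y'=\sqrt\delta\,\xi$ and $\theta'=\sqrt\delta\,\zeta$, and expand $\theta_k=-(1-\delta|\zeta|^2)^{1/2}$. We find that there $K_t=\{1+y_k>\delta\varphi_t^\delta(\xi)\}$, where, locally uniformly in $(\xi,t)$,
$$
\varphi^\delta_t(\xi)\to\varphi_t(\xi)=\max_\zeta\Big\{\xi\cdot\zeta-\frac{|\zeta|^2}2+t\omega(\zeta)\Big\}.
$$
As $t\to0$ we have, uniformly in $\xi$,
\begin{equation}\label{phi}
\varphi_t=\frac{|\xi|^2}2+t\omega+\frac{t^2}2|\nabla\omega|^2+O(t^3).
\end{equation}

Fix $\tau\in(0,1/2)$, to be chosen in Lemma \ref{layer}, and $j\in\{0,1,2\}$. Define the convex set
$$
D=\begin{cases}\{(y,x):\ y\in K_{\tau|x|},\ |x|<2\delta^{-1/2}\}&\text{if }n>k,\\ K_{j\tau}&\text{if }n=k.\end{cases}
$$
Put $x^j=(j,0,\dots,0)$. When $n=k$, everything involving $x$ is to be omitted. An \emph{approximation} of $D$ is a smooth uniformly convex domain $\Om$, invariant under $x\mapsto-x$, such that
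$$
(1-\delta^2)D\subset\Om\subset\overline\Om\subset D .
$$
Approximations exist, and they can be chosen to contain any given compact subset of $D$; see \cite[Section 3.4]{Sc}.

\subsection{The model equation}
For a function $\psi(\xi,s)$ with $s\ge0$, write $\nabla$ for the gradient in $\xi$, and set
$$
\mathcal M[\psi]=\det\begin{pmatrix}I+\nabla^2\psi&\nabla\psi_s\\ \nabla\psi_s^T&s^p+\psi_{ss}\end{pmatrix}-s^p .
$$
The linear part of $\mathcal M$ is $\mathcal L\psi=\psi_{ss}+s^p\Delta_\xi\psi$, and the quadratic part is
$$
\mathcal Q[\psi]=s^pS_2(\nabla^2\psi)+\psi_{ss}\Delta_\xi\psi-|\nabla\psi_s|^2 .
$$

Let $\alpha$ be the bounded solution of $\alpha''=s^p\alpha$ on $[0,\infty)$ with $\alpha(0)=1$. It is positive, decreasing and $O(e^{-s})$. Let $\beta$ solve
$$
\beta''-2s^p\beta=2s^p\alpha^2,\qquad\beta(0)=0,\qquad-2\alpha\le\beta\le0 .
$$
Such a solution exists because $-2\alpha$ is a subsolution and $0$ is a supersolution. We have $\beta<0$ on $(0,\infty)$, since a positive zero would be a maximum point with $\beta''>0$. The first two derivatives of $\alpha$ and $\beta$ are $O((1+s^p)e^{-s})$. Define
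$$
v=3+\alpha(s)(\cos\xi_1+\cos\xi_2),\qquad
\psi_t=tv+\frac{t^2}2\big(|\nabla v|^2+\beta(s)\cos\xi_1\cos\xi_2\big).
$$
Then $\mathcal Lv=0$, and consequently
$$
\tfrac12\mathcal L|\nabla v|^2+\mathcal Q[v]=s^p\big(|\nabla^2v|^2-(\Delta_\xi v)^2+S_2(\nabla^2v)\big)=-s^pS_2(\nabla^2v).
$$
Since $S_2(\nabla^2v)=\alpha^2\cos\xi_1\cos\xi_2$, the equation for $\beta$ cancels this term. So the terms of order $t$ and $t^2$ in $\mathcal M[\psi_t]$ vanish. Together with \eqref{phi} this gives, for small $t\ge0$,
\begin{equation}\label{err}
|\mathcal M[\psi_t]|\le Ct^3e^{-s/2},\qquad\Big|\psi_t(\xi,0)+\frac{|\xi|^2}2-\varphi_t(\xi)\Big|\le Ct^3,
\end{equation}
with $C=C(k,p)$. The key point is that
\begin{equation}\label{conc}
\psi_t(0,1)=t\,(3+2\alpha(1))+\frac{t^2}2\beta(1)
\end{equation}
is strictly concave in $t$, although the boundary values $\varphi_t(\xi)$ are jointly convex in $(\xi,t)$.

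\subsection{From the model to the solution}

\begin{lem}\label{layer}
There exist $\tau,\gamma>0$ and, for small $\delta$, points $y^0,y^1,y^2\in B$ with $y^1=(y^0+y^2)/2$, with the following property. Let $\delta\to0$ along a sequence and let $u$ solve \eqref{P} in an approximation $\Om$ of $D$. Assume that $\lambda\to\lambda_0$ and that, for some $M$ independent of $\delta$,
$$
|u-\Phi|\le M\delta\qquad\text{in }\Om\cap\{|x|\le3\}.
$$
Then, for small $\delta$, we have $(y^j,x^j)\in\Om$ and
$$
u(y^j,x^j)<\Phi(y^0)+\gamma\delta\quad\text{if }j=0,2,\qquad u(y^j,x^j)>\Phi(y^0)+\gamma\delta\quad\text{if }j=1 .
$$
\end{lem}

\begin{proof}
Define $d$ by $\lambda_0d^{p+2}=\delta$, and let $\mu^2=\delta/d^2=\lambda_0d^p$. Thus $\delta=o(d)$, $\delta=o(\mu^2)$, and $\mu$ is bounded. We use the coordinates $\xi=y'/\sqrt\delta$ and $s=(1+y_k)/d$, and we put $t=j\tau$.

\emph{The barriers.} Let $M'=M+\sup|\psi_t|$. In the box
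$$
Q=\{|\xi|\le R,\ 0\le s\le L,\ |x-x^j|\le\tau^2\}
$$
consider $\psi^\pm=\psi_t\pm q$, where
$$
q=C_1\tau^3(2-e^{-s/2})+M'\Big(\frac sL+\frac{|\xi|^2}{R^2}+\frac{|x-x^j|^2}{\tau^4}\Big).
$$
We take $\tau$ so small that $I+\nabla^2\psi_t\ge\frac12I$. The operator $\mathcal M$ is affine in $\psi_{ss}$, with coefficient $\det(I+\nabla^2\psi)$. So \eqref{err} gives, for $C_1=C_1(k,p)$ large,
$$
\pm\mathcal M\big[\psi_t\pm C_1\tau^3(2-e^{-s/2})\big]\le-\tau^3e^{-s/2}.
$$
Next we fix $L\ge2$ with $2M'/L\le\tau^3$. Then we fix $R$ so large that
\begin{equation}\label{strict}
\mathcal M[\psi^+]<0<\mathcal M[\psi^-],\qquad I+\nabla^2\psi^-\ge\tfrac14I\qquad\text{in }Q .
\end{equation}

Let $V^\pm=\Phi+\delta\psi^\pm$. In $Q\cap\Om$ we have $1-r=d\,s+O(\delta)$. The formulas for $\Phi'$ and $\Phi''$ then give, uniformly,
$$
D^2_yV^\pm=J\left[\begin{pmatrix}I+\nabla^2\psi^\pm&\nabla\psi^\pm_s\\ (\nabla\psi^\pm_s)^T&s^p+\psi^\pm_{ss}\end{pmatrix}+o(1)\right]J,
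$$
where $J=\operatorname{diag}(1,\dots,1,\mu)$. Moreover $D^2_{xy}V^\pm=0$ and $D^2_xV^\pm=O(\delta)$. Therefore
$$
S_k(D^2V^\pm)=\mu^2\big(s^p+\mathcal M[\psi^\pm]+o(1)\big),\qquad S_k(D^2u)=\lambda(-u)^p=\mu^2(s^p+o(1)).
$$
By \eqref{strict}, for small $\delta$ we get $S_k(D^2V^+)<S_k(D^2u)<S_k(D^2V^-)$. Also $D_y^2V^-$ is positive definite, with $k-1$ eigenvalues at least $c$ and the remaining one at least $c\mu^2$. Since $\delta=o(\mu^2)$, $V^-$ is admissible. It follows that neither $u-V^+$ nor $V^--u$ has an interior maximum in $Q\cap\Om$.

\emph{Boundary values.} On $\partial Q\cap\Om$ we have $q\ge M'$, so $V^-\le u\le V^+$ there. If $z\in\dO\cap Q$, then $z\in D$ and $z/(1-\delta^2)\notin D$. Hence $1+y_k=\delta(\varphi_{t'}(\xi)+o(1))$ for some $t'$ with $|t'-t|\le\tau^3$. In particular $s=o(1)$. By \eqref{err},
$$
\frac{u-\Phi}\delta=\frac{1-r}\delta+o(1)=\varphi_{t'}(\xi)-\frac{|\xi|^2}2+o(1)=\psi_t(\xi,s)+O(\tau^3)+o(1),
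$$
where the constant in $O(\tau^3)$ depends only on $k$ and $p$. If $C_1(k,p)$ was chosen large enough, then $V^-\le u\le V^+$ on $\dO\cap Q$ too, and so in all of $Q\cap\Om$. In particular
\begin{equation}\label{est}
|u-\Phi-\delta\psi_{j\tau}|\le(2C_1+1)\tau^3\delta\qquad\text{for }\xi=0,\ \ \tfrac12\le s\le2,\ \ x=x^j .
\end{equation}

\emph{The three points.} Let $m_j=\psi_{j\tau}(0,1)$ and $y^j=(0,\,-1+d+\delta jm_2/2)$. At these points $s\to1$, so $(y^j,x^j)\in\Om$. Also $\Phi(y^j)=\Phi(y^0)-\delta jm_2/2+o(\delta)$. By \eqref{est},
$$
\Big|\frac{u(y^j,x^j)-\Phi(y^0)}\delta-\Big(m_j-\frac{jm_2}2\Big)\Big|\le(2C_1+1)\tau^3+o(1).
$$
By \eqref{conc}, $m_j-jm_2/2$ is zero for $j=0,2$ and equals $|\beta(1)|\tau^2/2$ for $j=1$. We conclude by taking $\gamma=|\beta(1)|\tau^2/4$, with $\tau=\tau(k,p)$ so small that $(2C_1+1)\tau^3<\gamma$.
\end{proof}

\section{Proof of Theorems \ref{T1} and \ref{T2}}

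The following proposition verifies the hypotheses of Lemma \ref{layer} for $n>k$, assuming the convexity that we want to disprove.

\begin{prop}\label{close}
Let $n>k$. Let $\delta\to0$ along a sequence, let $u$ solve \eqref{P} in an approximation $\Om$ of $D$, and suppose that all sublevel sets of $u$ are convex. Then, after multiplying $u$ by a positive constant, we have for small $\delta$
$$
\lambda_0\le\lambda\le\lambda_0+C\delta,\qquad0\le u-\Phi\le C\delta\quad\text{in }\Om\cap\{|x|\le3\}.
$$
\end{prop}

\begin{proof}
Normalize $u$ so that $\max_{\overline\Om}u/\Phi=1$, and set $w=u-\Phi$. Then $0\le w\le|\Phi|\le1$, and $w$ vanishes at some point of $\Om$. By \eqref{touch}, $\lambda\ge\lambda_0$. By uniqueness $u$ is even in $x$, so the convexity of its sublevel sets gives
\begin{equation}\label{mono}
u(y,0)\le u(y,x).
\end{equation}
The matrix $a^{ij}=S_k^{ij}(D^2\Phi)$ is bounded and has no mixed entries in $(y,x)$. The radial direction of $\R^k$ is an eigenvector, with eigenvalue $(\Phi'/r)^{k-1}\ge c$.

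\medskip
\emph{Step 1: $\lambda\le\lambda_0+C\delta$.} We apply Lemma \ref{picone} to $\chi=\chi_1\chi_2\chi_3$. The factors are piecewise linear cutoffs in $1-r$, $1+y_k$ and $|x|$, which increase from $0$ to $1$ as follows:
\begin{itemize}
\item $\chi_1$ between $1-r=\delta$ and $1-r=2\delta$;
\item $\chi_2$ between $1+y_k=12\sqrt\delta$ and $1+y_k=24\sqrt\delta$;
\item $\chi_3$ between $|x|=\delta^{-1/2}$ and $|x|=\delta^{-1/2}/2$.
\end{itemize}
By \eqref{incl}, $\chi$ has compact support in $\Om$. We have $|\Phi|\le1-r\le1+y_k$, and the cap $B\cap\{1+y_k\le24\sqrt\delta\}$ has volume $O(\delta^{(k+1)/4})$. Therefore
$$
\int\Phi^2|D\chi|^2\le C\big(\delta+\delta^{(k+1)/4}+\delta\big)\delta^{-(n-k)/2},\qquad\int|\Phi|^{p+1}\chi^2\ge c\,\delta^{-(n-k)/2}.
$$
Since $k\ge3$, the claim follows. In particular
\begin{equation}\label{super}
S_k(D^2u)\le\lambda|\Phi|^p\le S_k(D^2\Phi)+C\delta .
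\end{equation}

\medskip
\emph{Step 2: $w\le C\delta$ at some point $(y,0)$ with $r\le1/2$.} Let $b(r)=e^{N(1-r)}-1$ and $\widehat\Phi=\Phi+\eta b$. For $N$ large and $\eta>0$ small, $D_y^2\widehat\Phi$ is positive definite in $\{1/2<r<1\}$, and there
$$
\det D^2_y\widehat\Phi\ge\det D_y^2\Phi+\eta(c\,b''-C|b'|)-C_N\eta^2\ge\det D^2_y\Phi+\eta .
$$
Take $\eta=2C\delta$, with $C$ as in \eqref{super}. For small $\delta$ we have $\widehat\Phi<0$ in $B$. So $u-\widehat\Phi$ is positive on $\dO$, while it is negative where $w=0$. It thus has a negative interior minimum, which by \eqref{mono} is attained at a point with $x=0$. If $r>1/2$ at this point, then $D^2u\ge D^2\widehat\Phi$ contradicts \eqref{super}. Hence $r\le1/2$, and $w<\eta b\le C\delta$ there.

\medskip
\emph{Step 3: a Harnack inequality.} Let $X=\delta^{-1/4}$ and $R\in[1/2,1)$. We claim that for small $\delta$ and all $|\bar x|\le X$,
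\begin{equation}\label{har}
\sup_Uw\le C_R\big(\inf_Uw+\delta\big),\qquad U=\{r\le R,\ |x-\bar x|\le1\}.
\end{equation}
By \eqref{incl}, the set $U'=\{r<(1+R)/2,\ |x-\bar x|<2\}$ lies in $\Om$ for small $\delta$. Suppose that \eqref{har} fails for every $C_R$. Then along a subsequence $\sup_Uw/(\inf_Uw+\delta)\to\infty$, and so $\inf_Uw\to0$. Translate so that $\bar x=0$.

Take any further subsequence, and let $w_*\ge0$ be its lower relaxed limit, $w_*(z)=\liminf_{\delta\to0,\,z'\to z}w(z')$. Then $w_*$ vanishes at a point of $U$. By \eqref{super}, $\Phi+w_*$ is a viscosity supersolution of $S_k(D^2\,\cdot\,)=S_k(D^2\Phi)$ in $U'$. Hopf's proof of the strong maximum principle applies. Indeed, if $a^{ij}h_{ij}>0$ on a closed annulus in $U'$, then $\Phi+\varepsilon h$ is an admissible strict subsolution there for small $\varepsilon$. Hence $w_*\equiv0$. Since the further subsequence was arbitrary, the infimum of $w$ over any fixed ball in $U'$ tends to $0$.

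Given $z\in U'$, choose $n+1$ tiny balls centered at the vertices of a small simplex around $z$. In each of them pick a point where $w=o(1)$. The convex hull of these points contains a fixed neighborhood of $z$. In that neighborhood $u$ is at most the largest of its values at the $n+1$ points, because its sublevel sets are convex. As $\Phi$ is continuous, this shows that $w\to0$ locally uniformly in $U'$.

The function $\Psi(z)=\Phi((\lambda/\lambda_0)^{1/(2k)}y)$ solves the same equation as $u$, and it converges smoothly to $\Phi$ in $U'$. By Savin's theorem, $D^2w\to0$ locally uniformly in $U'$. Subtracting the equations for $u$ and $\Phi$, we find that near $U$ the function $w\ge0$ solves a linear uniformly elliptic equation, with bounded coefficients and right-hand side $O(\delta)$. The Krylov--Safonov Harnack inequality \cite[Theorems 9.20 and 9.22]{GT} now bounds $\sup_Uw/(\inf_Uw+\delta)$. This contradiction proves \eqref{har}.

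Starting from Step 2, we iterate \eqref{har} with $R=1/2$ in unit steps of $\bar x$. We then apply it once with a general $R$. This gives $A\ge1$, independent of $R$ and $\delta$, such that
\begin{equation}\label{core}
w\le C_R\,\delta e^{A|x|}\qquad\text{for }r\le R,\ |x|\le X .
\end{equation}

\medskip
\emph{Step 4: up to the boundary.} Write $\ell=1-r$. By \eqref{lin} and $\lambda\ge\lambda_0$, we have $a^{ij}w_{ij}\ge0$ if $p=0$, and $a^{ij}w_{ij}\ge-k\lambda_0|\Phi|^{p-1}w$ if $p>0$. In both cases there is $\vartheta\in(0,1]$ with
$$
a^{ij}w_{ij}+C_2\,\ell^{\vartheta-1}w\ge0 .
$$
In $G=\Om\cap\{\ell<\ell_0,\ |x|<X\}$ consider
$$
H=\big(2-(\ell/\ell_0)^{1+\vartheta}\big)\cosh(A|x|).
$$
For a small $\ell_0$, independent of $\delta$, we have
$$
a^{ij}H_{ij}+C_2\,\ell^{\vartheta-1}H\le\ell^{\vartheta-1}\cosh(A|x|)\big(-c\,\ell_0^{-1-\vartheta}+C\ell_0^{-1}+C\big)<0 .
$$
Therefore $w/H$ attains its maximum on $\partial G$. There are three parts of $\partial G$ to check.
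\begin{itemize}
\item On $\dO$ we have $w=|\Phi|\le\ell\le C\delta(1+|x|)$, by \eqref{incl}.
\item On $\{\ell=\ell_0\}$ we use \eqref{core}.
\item On $\{|x|=X\}$ we have $w\le1\le\delta\cosh(AX)$.
\end{itemize}
So $w\le C\delta H$ in $G$. Together with \eqref{core}, this completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
For each small $\delta$ let $\Om$ be an approximation of $D$. Suppose that all the corresponding solutions have convex sublevel sets. By Proposition \ref{close}, Lemma \ref{layer} applies with $j=0,1,2$. It shows that $\{u<\Phi(y^0)+\gamma\delta\}$ contains $(y^0,x^0)$ and $(y^2,x^2)$, but not their midpoint $(y^1,x^1)$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
If $n>k$, take for both $\Om_0$ and $\Om_1$ the domain of Theorem \ref{T2}.

Let $n=k$. Multiplying all solutions by the same constant, we may assume $\lambda=\lambda_0$. Let $\Om_0$ and $\Om_1$ be approximations of $K_0$ and $K_{2\tau}$. Then $\overline{\Om_{1/2}}$ is a compact subset of $K_\tau$, so it lies in an approximation $\Om'$ of $K_\tau$. Let $u'$ be the solution in $\Om'$.

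Each of the domains $\Om_0,\Om_1,\Om'$ lies between $B_\rho$ and $B$, with $\rho=1-C\delta$. By \eqref{touch}, its solution is at least $\Phi$, and in $B_\rho$ it is at most $\rho^{2k/(k-p)}\Phi(y/\rho)$. Outside $B_\rho$ we have $|\Phi|\le C\delta$. So all three solutions are within $C\delta$ of $\Phi$, and Lemma \ref{layer} applies. Together with \eqref{touch}, it gives
$$
u_{1/2}(y^1)\ge u'(y^1)>\max\{u_0(y^0),u_1(y^2)\}.\qquad\qedhere
$$
\end{proof}

\section{Proof of Theorem \ref{T3}}

From now on $2\le k\le n$ and $x$ denotes a point of $\R^n$. We write $g=|Du|$ and $\sigma_j=S_j(\kappa)$, where $\kappa$ refers to $\dO$ or to a level set of $u$.

We will use the following formula. If $u\in C^{1,1}(\overline\Om)$, $u\le0$, $u=0$ on $\dO$, and $\zeta$ is Lipschitz, then
\begin{equation}\label{green}
\int_\Om\big(j\,\zeta S_j(D^2u)+S_j^{il}(D^2u)\,u_i\zeta_l\big)=\int_{\dO}\zeta\,g^j\sigma_{j-1},\qquad1\le j\le n .
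\end{equation}
For smooth $u$ vanishing on $\dO$ this is the divergence theorem, because $S_j^{il}u_i\nu_l=u_\nu^j\sigma_{j-1}$ on $\dO$. The general case follows by approximation in $W^{2,q}\cap W_0^{1,q}$ with $q>n$.

\subsection{An integral inequality}
The next proposition requires neither convexity nor starshapedness.

\begin{prop}\label{key}
Let $\Om$ be a smooth strictly $(k-1)$-convex domain. Let $u\in C^\infty(\Om)\cap C^{1,1}(\overline\Om)$ be a negative admissible solution of $S_k(D^2u)=f(u)$ vanishing on $\dO$, where $f$ is continuous on $(-\infty,0]$. Set
$$
E=\int_\Om|u|f(u),\qquad F=\int_\Om\int_{u(x)}^0f(s)\,ds\,dx .
$$
Then
\begin{equation}\label{poh}
\int_{\dO}g^{k+1}\sigma_{k-1}\,x\cdot\nu=(k+1)nF-(n-2k)E,
\end{equation}
and, with $\phi$ as in \eqref{speed},
\begin{equation}\label{main}
\int_{\dO}g^{k+1}\sigma_{k-1}\,\phi\ge0 .
\end{equation}
Equality in \eqref{main} holds only if $\Om$ is a ball.
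\end{prop}

\begin{proof}
Taking $j=k$ and $\zeta=u$ in \eqref{green} gives
\begin{equation}\label{en}
\int_\Om S_k^{il}u_iu_l=kE .
\end{equation}
Formula \eqref{poh} is the known Pohozaev identity (see \cite{BNST}); we check it under our regularity assumption. By \eqref{green} with $j=k$ and $\zeta=x\cdot Du$, and by \eqref{alg}, its left-hand side equals
$$
(k+1)\int_\Om(x\cdot Du)f(u)+kE-\int_\Om S_{k+1}^{im}u_ix_m .
$$
Integration by parts shows that the first integral is $nF$ and that the last is $(n-k)E$. This proves \eqref{poh}.

Now take $j=k-1$ and $\zeta=|Du|^2$ in \eqref{green}. By \eqref{alg} and \eqref{en},
\begin{equation}\label{flux}
\int_{\dO}g^{k+1}\sigma_{k-2}=(k+1)\int_\Om g^2S_{k-1}(D^2u)-2kE .
\end{equation}

We estimate the last integrand at a point where $Du\ne0$. Choose coordinates in which $Du=ge_n$ and $u_{il}=g\kappa_i\delta_{il}$ for $i,l<n$. Then
$$
S_j(D^2u)=g^j\sigma_j+g^{j-1}\sigma_{j-1}u_{nn}-g^{j-2}\sum_{i<n}u_{in}^2\frac{\partial\sigma_{j-1}}{\partial\kappa_i},
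$$
and $S_k^{il}u_iu_l=g^{k+1}\sigma_{k-1}$. Eliminating $u_{nn}$ between the cases $j=k-1$ and $j=k$, we get
\begin{multline*}
g\,\sigma_{k-1}S_{k-1}(D^2u)-\sigma_{k-2}S_k(D^2u)\\
=g^k(\sigma_{k-1}^2-\sigma_k\sigma_{k-2})+g^{k-2}\sigma_{k-2}^2\sum_{i<n}u_{in}^2\frac{\partial}{\partial\kappa_i}\Big(\frac{\sigma_{k-1}}{\sigma_{k-2}}\Big).
\end{multline*}
The last sum is nonnegative, because $\sigma_{k-1}/\sigma_{k-2}$ is increasing in $\Gamma_{k-1}$. The Newton--Maclaurin inequalities in $n-1$ variables give
$$
\sigma_{k-1}^2-\sigma_k\sigma_{k-2}\ge\frac n{k(n-k+1)}\,\sigma_{k-1}^2,\qquad\frac{\sigma_{k-2}}{\sigma_{k-1}}\ge c_*\frac{n-1}{\sigma_1}.
$$
Hence
$$
g^2S_{k-1}(D^2u)\ge c_*\,g\,f(u)\frac{n-1}{\sigma_1}+\frac n{k(n-k+1)}\,S_k^{il}u_iu_l .
$$

By Sard's theorem, for almost every $s\in(\min u,0)$ the set $\{u<s\}$ is a finite union of smooth domains with $\sigma_1>0$. The coarea formula and \eqref{HK} yield
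\begin{equation}\label{coarea}
\int_{\{Du\ne0\}}g\,f(u)\frac{n-1}{\sigma_1}\ge n\int_{\min u}^0f(s)\,|\{u<s\}|\,ds=nF .
\end{equation}
We insert these estimates in \eqref{flux} and use \eqref{en}. This gives
\begin{align*}
\int_{\dO}g^{k+1}\sigma_{k-2}&\ge(k+1)c_*nF+\Big(\frac{(k+1)n}{n-k+1}-2k\Big)E\\
&=c_*\big((k+1)nF-(n-2k)E\big).
\end{align*}
By \eqref{poh}, this is \eqref{main}.

If equality holds in \eqref{main}, then it holds in \eqref{coarea}. So for almost every $s$ all components of $\{u<s\}$ are balls. As $s\to0$, the components containing a fixed point increase to $\Om$. Thus $\Om$ is a ball.
\end{proof}

\subsection{Monotonicity along the flow}
Let $\Om_t$ be the family of Section 2.3. Both functionals are homogeneous under dilations and monotone under inclusion, and the domains $\Om_t$ are strictly starshaped. Hence $\tau_k(\Om_t)$ and $\Lambda_k(\Om_t)$ are continuous in $t$, and they tend to $\tau_k(\Om^*)$ and $\Lambda_k(\Om^*)$ as $t\to\infty$.

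\medskip
\emph{The torsional rigidity.} The linearized equation is uniformly elliptic up to the boundary. By the implicit function theorem, the torsion function of $\Om_t$ depends smoothly on $t$. Its derivative $\dot u$ satisfies $S_k^{il}\dot u_{il}=0$ in $\Om_t$ and $\dot u=-g\phi$ on $\dO_t$. Since $S_k^{il}u_{il}=k$, Green's formula gives
$$
\frac d{dt}\int_{\Om_t}|u|=-\frac1k\int_{\Om_t}\dot u\,S_k^{il}u_{il}=\frac1k\int_{\dO_t}g^{k+1}\sigma_{k-1}\phi .
$$
By Proposition \ref{key}, this is nonnegative for all $t$, and it is positive at $t=0$ unless $\Om$ is a ball. This proves the statement about $\tau_k$.

\medskip
\emph{The eigenvalue.} The eigenfunction is only known to be $C^{1,1}$ up to the boundary, so we prove a one-sided formula. Fix $t$, let $u$ be the eigenfunction of $\Om_t$ with $\int|u|^{k+1}=1$, and put $\Lambda=\Lambda_k(\Om_t)$. We claim that
\begin{equation}\label{dini}
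\limsup_{h\downarrow0}\frac{\Lambda_k(\Om_{t+h})-\Lambda}h\le-\int_{\dO_t}g^{k+1}\sigma_{k-1}\phi .
\end{equation}

Choose $N$ such that $\phi_0=N\,x\cdot\nu-\phi>0$ on $\dO_t$. The domains $\Om^h=e^{-Nh}\Om_{t+h}$ start from $\Om_t$ and move inward with initial speed $\phi_0$. Let $\psi$ be a positive Lipschitz function on $\overline\Om_t$ with $\psi>g\phi_0$ on $\dO_t$. For small $h>0$ we have $|u|<h\psi$ on $\overline\Om_t\setminus\Om^h$. Therefore
$$
\chi=(1-h\psi/|u|)_+
$$
has compact support in $\Om^h$.

We apply Lemma \ref{picone} in $\Om^h$, with $u$ in the role of $\Phi$ and the eigenfunction of $\Om^h$ as the second function. Let $a^{il}=S_k^{il}(D^2u)$, which is bounded, and let $G_h=\{|u|>h\psi\}$. By dominated convergence, $\int_{G_h}h/|u|\to0$. So the lemma gives
\begin{equation}\label{Ih}
k\Lambda\Big(\big(\Lambda_k(\Om^h)/\Lambda\big)^{1/k}-1\Big)(1+o(1))\le hI_h+o(h),
\end{equation}
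where
$$
I_h=h\int_{G_h}\psi^2\,\frac{a^{il}u_iu_l}{u^2}.
$$

To evaluate $I_h$, use \eqref{green} with $j=k$ and $\zeta=\min\{\psi,h\psi^2/|u|\}$. This function equals $\psi$ outside $G_h$, it is uniformly bounded, and it tends to $0$ in $\Om_t$. In $G_h$ its gradient is $h\psi^2Du/u^2+O(h/|u|)$. Since $|\Om_t\setminus G_h|\to0$, we obtain
$$
\lim_{h\downarrow0}I_h=\int_{\dO_t}\psi\,g^k\sigma_{k-1}.
$$
We insert this in \eqref{Ih} and let $\psi$ decrease to $g\phi_0$ on $\dO_t$. Then
$$
\limsup_{h\downarrow0}\frac{\Lambda_k(\Om^h)-\Lambda}h\le\int_{\dO_t}g^{k+1}\sigma_{k-1}\phi_0=2kN\Lambda-\int_{\dO_t}g^{k+1}\sigma_{k-1}\phi .
$$
The equality comes from \eqref{poh}, with $E=(k+1)F=\Lambda$. Since $\Lambda_k(\Om_{t+h})=e^{-2kNh}\Lambda_k(\Om^h)$, the claim \eqref{dini} follows.

By \eqref{dini} and Proposition \ref{key}, the continuous function $t\mapsto\Lambda_k(\Om_t)$ has nonpositive upper right derivative everywhere, so it is nonincreasing. That derivative is negative at $t=0$ unless $\Om$ is a ball. This completes the proof of Theorem \ref{T3}.\qed

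\section{Final remarks and open problems}

\subsection{The mean width}
One more consequence of \eqref{comp} in \cite[Theorem 1.5]{Sa} is the inequality $\|u\|_{L^q}\le\|u^\sharp\|_{L^q}$ for $0<q\le\infty$. Here $u^\sharp$ is the torsion function of the ball with the same mean width as $\Om$. For smooth uniformly convex $\Om$ this inequality also survives for all $k$ and $n$, by known results. Let $w$ be the convex solution of $\det D^2w=\binom nk^{-n/k}$ vanishing on $\dO$. Maclaurin's inequality gives $S_k(D^2w)\ge1$, so $w\le u$, with equality in balls (compare \cite{MPS}). It remains to apply Tso's comparison theorem \cite{Tso} to $w$.

\subsection{Open problems}
We have neither proved nor disproved the Brunn--Minkowski inequalities for $\tau_k$ and $\Lambda_k$ when $3\le k\le n-1$. Theorem \ref{T1} rules out a proof through a pointwise comparison such as \eqref{comp}, but it is not evidence against the inequalities themselves. Indeed, for $k=n\ge3$ the pointwise comparison fails while the Brunn--Minkowski inequalities hold \cite{Sa05,Ha}.

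It is also natural to ask whether Theorem \ref{T3} holds for all strictly $(k-1)$-convex domains. Proposition \ref{key} does hold in that generality. What is missing is a flow that takes such a domain to a ball.

\begin{thebibliography}{99}

\bibitem{Bo} C. Borell, \emph{Greenian potentials and concavity}, Math. Ann. \textbf{272} (1985), 155--160.

\bibitem{BNST} B. Brandolini, C. Nitsch, P. Salani, C. Trombetti, \emph{Serrin-type overdetermined problems: an alternative proof}, Arch. Ration. Mech. Anal. \textbf{190} (2008), 267--280.

\bibitem{BNT} B. Brandolini, C. Nitsch, C. Trombetti, \emph{Shape optimization for Monge--Amp\`ere equations via domain derivative}, Discrete Contin. Dyn. Syst. Ser. S \textbf{4} (2011), 825--831.

\bibitem{BL} H. J. Brascamp, E. H. Lieb, \emph{On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation}, J. Funct. Anal. \textbf{22} (1976), 366--389.

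\bibitem{BHW} S. Brendle, P.-K. Hung, M.-T. Wang, \emph{A Minkowski inequality for hypersurfaces in the anti-de Sitter--Schwarzschild manifold}, Comm. Pure Appl. Math. \textbf{69} (2016), 124--144.

\bibitem{CNS} L. Caffarelli, L. Nirenberg, J. Spruck, \emph{The Dirichlet problem for nonlinear second order elliptic equations, III}, Acta Math. \textbf{155} (1985), 261--301.

\bibitem{CW} K.-S. Chou, X.-J. Wang, \emph{A variational theory of the Hessian equation}, Comm. Pure Appl. Math. \textbf{54} (2001), 1029--1064.

\bibitem{Co} A. Colesanti, \emph{Brunn--Minkowski inequalities for variational functionals and related problems}, Adv. Math. \textbf{194} (2005), 105--140.

\bibitem{DG} F. Della Pietra, N. Gavitone, \emph{Upper bounds for the eigenvalues of Hessian equations}, arXiv:1209.0877.

\bibitem{Ge} C. Gerhardt, \emph{Flow of nonconvex hypersurfaces into spheres}, J. Differential Geom. \textbf{32} (1990), 299--314.

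\bibitem{GT} D. Gilbarg, N. S. Trudinger, \emph{Elliptic partial differential equations of second order}, 2nd ed., Springer, 1983.

\bibitem{GL} P. Guan, J. Li, \emph{The quermassintegral inequalities for $k$-convex starshaped domains}, Adv. Math. \textbf{221} (2009), 1725--1732.

\bibitem{Ha} D. Hartenstine, \emph{Brunn--Minkowski-type inequalities related to the Monge--Amp\`ere equation}, Adv. Nonlinear Stud. \textbf{9} (2009), 277--294.

\bibitem{HLXY} Y. Huang, Q. Li, S. Xie, H. Yang, \emph{A flow approach to the monotonicity of shape functionals}, arXiv:2502.09485.

\bibitem{LMQS} J. Li, X.-N. Ma, G. Qiu, P. Salani, \emph{A Brunn--Minkowski inequality and convexity for the 2-Hessian eigenvalue in convex domains}, arXiv:2609.09175.

\bibitem{LMX} P. Liu, X.-N. Ma, L. Xu, \emph{A Brunn--Minkowski inequality for the Hessian eigenvalue in three-dimensional convex domain}, Adv. Math. \textbf{225} (2010), 1616--1633.

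\bibitem{MX} X.-N. Ma, L. Xu, \emph{The convexity of solution of a class Hessian equation in bounded convex domain in $\R^3$}, J. Funct. Anal. \textbf{255} (2008), 1713--1723.

\bibitem{MPS} A. L. Masiello, G. Paoli, F. Salerno, \emph{On some functionals for which the ball is a saddle shape}, arXiv:2609.17083.

\bibitem{Qiu} G. Qiu, \emph{Nonconvex sublevel sets for the three-dimensional special Lagrangian equation}, arXiv:2608.08186.

\bibitem{Ros} A. Ros, \emph{Compact hypersurfaces with constant higher order mean curvatures}, Rev. Mat. Iberoamericana \textbf{3} (1987), 447--453.

\bibitem{Sa05} P. Salani, \emph{A Brunn--Minkowski inequality for the Monge--Amp\`ere eigenvalue}, Adv. Math. \textbf{194} (2005), 67--86.

\bibitem{Sa} P. Salani, \emph{Convexity of solutions and Brunn--Minkowski inequalities for Hessian equations in $\R^3$}, Adv. Math. \textbf{229} (2012), 1924--1948. Numbering as in arXiv:1101.0496.

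\bibitem{Sav} O. Savin, \emph{Small perturbation solutions for elliptic equations}, Comm. Partial Differential Equations \textbf{32} (2007), 557--578.

\bibitem{Sav2} O. Savin, \emph{A localization theorem and boundary regularity for a class of degenerate Monge--Amp\`ere equations}, J. Differential Equations \textbf{256} (2014), 327--388.

\bibitem{Sc} R. Schneider, \emph{Convex bodies: the Brunn--Minkowski theory}, 2nd ed., Cambridge University Press, 2014.

\bibitem{Tr} N. S. Trudinger, \emph{On new isoperimetric inequalities and symmetrization}, J. Reine Angew. Math. \textbf{488} (1997), 203--220.

\bibitem{Tso} K. Tso, \emph{On symmetrization and Hessian equations}, J. Analyse Math. \textbf{52} (1989), 94--106.

\bibitem{Ur} J. Urbas, \emph{On the expansion of starshaped hypersurfaces by symmetric functions of their principal curvatures}, Math. Z. \textbf{205} (1990), 355--372.

\bibitem{W} X.-J. Wang, \emph{A class of fully nonlinear elliptic equations and related functionals}, Indiana Univ. Math. J. \textbf{43} (1994), 25--54.

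\bibitem{W2} X.-J. Wang, \emph{The $k$-Hessian equation}, in Lecture Notes in Math. \textbf{1977}, Springer, 2009.

\end{thebibliography}
\end{document}
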